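# The linearized phonon Boltzmann equation from lattice dynamics, for all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the lattice nonlinear Schrödinger equation and the pinned quartic crystal in thermal equilibrium, in dimension $d\ge3$, with coupling $\lambda\to0$. We prove that on space and time scales $\lambda^{-2}$ the correlations of the mode energies obey the full linearized phonon Boltzmann equation, on every bounded interval of kinetic time. The dynamics has no noise, and the result is uniform in large volumes. We also obtain the Lukkarinen–Spohn theorem for all kinetic times, Gaussian fluctuations, the kinetic limit of the Green–Kubo correlation, and heat diffusion in an iterated limit.

## 1. Introduction

### 1.1 Previous results

Lukkarinen and Spohn [LS] proved that the equilibrium covariance of the lattice NLS field is damped at the rate predicted by kinetic theory. Their theorem needs $d\ge4$ and a short kinetic time. It detects only the loss term of the collision operator. Madsen, Nam, Spohn and Tran [MNST] recently proved the analogue for fermions, with the same three restrictions, and note that long times require new ideas.

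Heat transport is governed by correlations of quadratic observables, which involve the whole linearized collision operator. Their kinetic limit and the associated Gaussian fluctuation theory are conjectured in [Sp1].

Deng and Hani [DH1, DH2] derived the nonlinear wave kinetic equation for as long as it has a regular solution. They treat the continuum NLS, with independent Fourier modes, in a box whose size is tied to the coupling. This does not cover lattices, interacting Gibbs states, or the thermodynamic limit taken first. The derivation for the FPUT chain [VW] stops short of the kinetic time. For hard spheres, equilibrium fluctuations at all kinetic times were obtained in [BGSS]. To my knowledge, no derivation of the linearized phonon Boltzmann equation from a deterministic lattice was known, even for a short kinetic time.

### 1.2 Models

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $\Lambda^*=2\pi\Lambda/L\subset\mathbb T^d$. The measure $dk$ on $\mathbb T^d$ has mass one, and the Fourier transform on $\Lambda$ is unitary. Let $\omega>0$ be even and real analytic on $\mathbb T^d$, acting as a Fourier multiplier. In canonical variables $\phi_x=(q_x,p_x)$, with $\psi=(q+ip)/\sqrt2$, the two Hamiltonians are

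$$\text{NLS: } H=\langle\psi,\omega\psi\rangle+\frac\lambda2\sum_x|\psi_x|^4,\qquad \text{crystal: } H=\frac12\|p\|^2+\frac12\|\omega q\|^2+\frac\lambda4\sum_xq_x^4 .$$

Here $\lambda>0$, and $\mathbb E$ is expectation in the Gibbs measure $Z^{-1}e^{-H}$. Other temperatures amount to rescaling $\lambda$. For NLS, the chemical potential is included in $\omega$.

Put $\omega_\mu=\omega+\mu$ for NLS and $\omega_\mu=(\omega^2+\mu)^{1/2}$ for the crystal. The renormalized frequency $\omega_*$ is $\omega_\mu$ with $\mu=2\lambda\mathbb E|\psi_0|^2$, respectively $\mu=3\lambda\mathbb Eq_0^2$. The normal modes are
$$b(k)=\omega_*^{1/2}\hat\psi(k),\qquad\text{respectively}\qquad b(k)=(\omega_*\hat q(k)+i\hat p(k))/\sqrt2 .$$
Thus $|b(k)|^2$ is the energy of mode $k$. Its fluctuation field, at wave vector $K\in\Lambda^*$ and kinetic time $t$, is
$$X_K(f,t)=|\Lambda|^{-1/2}\sum_{k}f(k)\Big(b(k+K)\overline{b(k)}-\mathbb E\big[b(k+K)\overline{b(k)}\big]\Big)\Big|_{\text{time }t/\lambda^2}.$$

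Define
$$S_t(x)=\int e^{ik\cdot x-it\omega_\mu(k)}dk,\qquad S_t^\pm(K)=\int e^{-it(\omega_\mu(k)\pm\omega_\mu(K-k))}dk .$$
We assume that, for some $\delta\in(0,\frac12)$ and uniformly in small $\mu\ge0$,
$$\text{(D1)}\ \ \|S_t\|_{\ell^3}^3\le C\langle t\rangle^{-1-\delta},\qquad\qquad \text{(D2)}\ \ \|S^\pm_t\|_{L^{2+\delta}(\mathbb T^d)}\le C\langle t\rangle^{-1}.$$

A *particle* is a pair $\alpha=(k,\sigma)$ with $\sigma=\pm1$, and $\bar\alpha=(-k,-\sigma)$. For four particles $\alpha_0,\dots,\alpha_3$ set
$$v=2\cdot\mathbf 1\Big(\sum\sigma_j=0\Big)\prod\omega(k_j)^{-1/2}\ \ \text{(NLS)},\qquad v=\frac32\prod\omega(k_j)^{-1}\ \ \text{(crystal)},$$
$$D=\sum_{j=0}^3\sigma_j\omega(k_j),\qquad \chi_f=\sum_{j=0}^3\sigma_j\omega(k_j)f(\sigma_jk_j).$$
Let $\int_{\alpha_0}$ denote summation over $\sigma_1,\sigma_2,\sigma_3$ and integration over $k_1,k_2$, with $k_3=-k_0-k_1-k_2$. The damping coefficient and the linearized collision operator are
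$$\Gamma_{\alpha_0}=\frac{\sigma_0\omega(k_0)}6\int_0^\infty\!dt\int_{\alpha_0}v^2\,(\sigma_0\omega(k_0)-D)\,e^{itD},\qquad \mathcal Cf(k)=\frac\pi3\,\omega(k)\int_{(k,+)}v^2\,\delta(D)\,\chi_f. \tag{1}$$
Section 2 shows that these are well defined and that $\mathcal C$ is bounded and nonnegative on $L^2(\mathbb T^d)$. For NLS, $\partial_tf=-\mathcal Cf$ is the wave kinetic equation of [LS], linearized by writing the spectrum as $(1+f)/\omega$.

### 1.3 Results

**Theorem 1.** *Assume (D1) and (D2). Take any sequence $\lambda\to0$ with $L\ge\lambda^{-10}$. The limits in (a) and (b) hold uniformly on every bounded interval of times $t\ge0$.*

*(a) If $k_\lambda\in\Lambda^*$ tends to $k$, then*
$$e^{it\omega_*(k_\lambda)/\lambda^2}\,\mathbb E\big[\overline{b(k_\lambda,0)}\,b(k_\lambda,t/\lambda^2)\big]\to e^{-t\Gamma_{(k,+)}}.$$

*(b) If $K/\lambda^2\to\xi\in\mathbb R^d$ and $f,g$ are continuous, then*
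$$\mathbb E\big[\overline{X_K(g,0)}\,X_K(f,t)\big]\to\big\langle g,\,e^{-t(i\xi\cdot\nabla\omega+\mathcal C)}f\big\rangle .$$

*(c) If also $L\ge\exp(|\log\lambda|^3)$, then the field $X_0(f,t)$, for real continuous $f$, converges in finite-dimensional distributions to the centered Gaussian process with covariance $\langle g,e^{-|t-s|\mathcal C}f\rangle$.*

Condition (D1) is assumption DR2 of [LS], and (D2) follows from their DR3 when $d\ge4$. So (a) contains their theorem, without the time restriction, their crossing assumption or their clustering assumption.

The *nearest-neighbor models* have $m_0^2+2\sum_j(1-\cos k_j)$, with $m_0>0$, equal to $\omega$ (NLS) or to $\omega^2$ (crystal).

**Theorem 2.** *Consider either nearest-neighbor model in any dimension $d\ge3$.*

*(a) (D1) and (D2) hold, $\ker\mathcal C=\operatorname{span}\{1,1/\omega\}$, and $\mathcal C$ has a spectral gap.*

*(b) For the crystal, let $j=-\frac12\sum_xp_x(q_{x+\mathbf e_1}-q_{x-\mathbf e_1})$ be the total energy current. Then*
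$$|\Lambda|^{-1}\mathbb E[j(0)j(t/\lambda^2)]\to\langle\partial_1\omega,e^{-t\mathcal C}\partial_1\omega\rangle .$$
*The limit decays exponentially, and its time integral is finite and positive.*

*(c) Let $\Pi$ be the orthogonal projection onto $\ker\mathcal C$, and $\mathcal D(\xi)=\Pi(\xi\cdot\nabla\omega)\mathcal C^{-1}(\xi\cdot\nabla\omega)\Pi$. This is positive definite on $\ker\mathcal C$ for $\xi\ne0$. For $f,g\in\ker\mathcal C$,*
$$\lim_{\kappa\downarrow0}\ \lim_{\lambda\to0,\ K/\lambda^2\to\kappa\xi}\mathbb E\big[\overline{X_K(g,0)}\,X_K(f,t/\kappa^2)\big]=\langle g,e^{-t\mathcal D(\xi)}f\rangle .$$

Part (c) is the coupled diffusion of energy ($f=1$) and phonon number ($f=1/\omega$). The limit $\lambda\to0$ is taken first. We make no claim about the conductivity at fixed $\lambda$, or about the nonlinear equation far from equilibrium.

### 1.4 Method

The flow is unitary on $L^2$ of the Gibbs measure. It therefore suffices to find the limit of its resolvent at $\lambda^2\zeta$ for *large* $\zeta$, since this determines the limiting spectral measure and hence all times.

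We first prove an a priori bound for the true resolvent that loses only a fixed power of $|\log\lambda|$ (Section 4). We then construct an approximate solution of the resolvent equation in which damped particles repeatedly split into three (Section 5). A flux identity shows that its component of degree $n$ is of size $n^{-c\zeta}$, up to a fixed power of $|\log\lambda|$. We stop at a degree of almost logarithmic size. For large $\zeta$, this gain beats the losses.

Several ingredients come from earlier work. Wick polynomials of a non-Gaussian measure are used as in [LM]. Truncation at degree $|\log\lambda|/\log|\log\lambda|$ and removal of exceptional momenta appear in [LS]. Hierarchies with $L^2$ a priori bounds appear in [BGSS, DSR]. The triangular ansatz is modeled on work on stochastic dynamics [LQSY, CGT]. Lemma 7 is a Kato smoothing estimate in the spirit of [KM].

### 1.5 Conventions

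Write
$$\varepsilon=\lambda^2,\qquad \ell=\log(1/\lambda),\qquad N=\lfloor a\ell/\log\ell\rfloor .$$
The exponent $\gamma>0$ is fixed and small, depending only on $d$ and $\delta$. Operator bounds are for polynomials of degree at most $4N+4\le\ell$.

The symbol $\mathfrak c$ denotes a quantity bounded by $\ell^{CN}\le\lambda^{-Ca}$. The exponents $C$ in $\ell^C$ and $\ell^{CN}$ never depend on $a$, on $\zeta$ or on the test functions; $\lambda$ is taken small depending on these. Only finitely many such exponents occur. We fix $a>0$ so small that always $\mathfrak c\le\lambda^{-\gamma/2}$.

$\operatorname{Av}$ denotes a uniform average over momenta in $\Lambda^*$. The energy of a particle is $e_\alpha=\sigma\omega_*(k)$, and $|x|_\varepsilon=(x^2+\varepsilon^2)^{1/2}$.

## 2. Dispersive estimates

Let $\|g\|_W\le C\|g\|_{C^d}$ be the $\ell^1$ norm of the Fourier coefficients of $g$. Passing to position space and using the inequalities of Hölder and Young, (D1) gives
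$$\Phi^0(t):=\int_{k_1+k_2+k_3=K}\prod_{j=1}^3g_j(k_j)e^{-it\sigma_j\omega_\mu(k_j)},\qquad|\Phi^0(t)|\le C\langle t\rangle^{-1-\delta}\prod_j\|g_j\|_W. \tag{2}$$
For smooth $g_j$, the function $e^{itE}\Phi^0(t)$ is Lipschitz in $(K,E,\mu)$ with constant $C\langle t\rangle$. Combining the two bounds,
$$I=\int_0^\infty e^{itE}\Phi^0(t)\,dt$$
is Hölder continuous in $(K,E,\mu)$. It is also a bounded trilinear form in the $g_j$. Hence $\Gamma$ is well defined and Hölder continuous.

We interpret $\delta(D)$ as the limit of $\delta_y(D)=y/(\pi(y^2+D^2))$ as $y\downarrow0$. By (2) the limit exists for smooth $f$, uniformly in $k$, and $\int_{\alpha_0}\delta_y(D)\le C$. By symmetry, the regularized collision operator has quadratic form
$$\frac\pi{24}\sum_{\sigma_0}\int dk_0\int_{\alpha_0}v^2\delta_y(D)|\chi_f|^2\le C\|f\|_2^2. \tag{3}$$
So it converges strongly to a bounded operator $\mathcal C\ge0$. Since $D\delta(D)=0$,
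$$\operatorname{Re}\Gamma_{\alpha_0}=\frac\pi6\omega(k_0)^2\int_{\alpha_0}v^2\delta(D)\ge0. \tag{4}$$

**Lemma 1.** *Uniformly in $K$, in $E\in\mathbb R$ and in the signs,*
$$\operatorname{Av}_{k_1+k_2+k_3=K}|e_{\alpha_1}+e_{\alpha_2}+e_{\alpha_3}-E|_\varepsilon^{-1}\le C\ell .$$
*The even function*
$$m(K)=\sup_{E,\sigma_1,\sigma_2}\operatorname{Av}_{k_1+k_2=K}|e_{\alpha_1}+e_{\alpha_2}-E|_\varepsilon^{-1}$$
*satisfies $\operatorname{Av}m^{2+\delta}\le\ell^C$. The exceptional set $\mathcal E=\{K\in\Lambda^*:m(K)>\lambda^{-1+\gamma}\}$ satisfies $|\mathcal E|/|\Lambda|\le\lambda^{2+2\gamma}$.*

*Proof.* The summands are $C\varepsilon^{-2}$-Lipschitz in all momenta. Since $L\ge\lambda^{-10}$, we may replace averages by integrals. We have
$$|x|_\varepsilon^{-1}=\pi^{-1}\int_{\mathbb R}e^{-itx}K_0(\varepsilon|t|)\,dt,$$
where the Bessel function satisfies $0\le K_0(s)\le C(1+\log_+(1/s))e^{-s}$. Now apply (2) for the first bound, (D2) and Minkowski's inequality for the second, and Chebyshev's inequality for the third. ∎

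Let $\tilde\Gamma_\alpha$ be $\Gamma_\alpha$ convolved in $k$ with a nonnegative mollifier of width $\lambda^{\delta/(3d)}$. Then, for a constant $b_0>0$,
$$0\le\operatorname{Re}\tilde\Gamma_\alpha\le|\tilde\Gamma_\alpha|\le b_0,\qquad|\tilde\Gamma_\alpha-\Gamma_\alpha|\le C\lambda^\gamma .$$

**Lemma 2.** *Let the $g_j$ range over a bounded set of smooth functions. For $E\in\mathbb R$, $\operatorname{Re}y\ge0$ and $\tau\ge0$, put*
$$\Phi(t)=e^{-\varepsilon t}\operatorname{Av}_{k_1+k_2+k_3=K}\prod_jg_j(k_j)e^{-t(ie_{\alpha_j}+\varepsilon\tilde\Gamma_{\alpha_j})},\qquad\Psi(\tau)=\int_0^\infty e^{-s(y-iE)}\Phi(\tau+s)\,ds .$$
*Then $|\Psi|\le\Psi_*$ for a function $\Psi_*$, independent of $K,E,y$, with $\lambda\|\Psi_*\|_{L^2(\mathbb R_+)}\le C\lambda^\delta$. Moreover, with $I$ evaluated at $\mu=0$,*
$$|\Psi(0)|\le C,\qquad|\Psi(0)-I|\le C(\lambda^\gamma+|y|^\delta).$$

*Proof.* For $s\ge0$ we have $\|e^{-s\tilde\Gamma}-1\|_W\le C\lambda^{-\delta/3}s(1+s)^d$. Replacing the average by an integral costs $C\langle t\rangle e^{-\varepsilon t}/L$. So (2), with $\omega_\mu=\omega_*$, gives
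$$|\Phi(t)-e^{-\varepsilon t}\Phi^0(t)|\le C\lambda^{-\delta}\min(\varepsilon\langle t\rangle,1)\langle t\rangle^{-1-\delta}e^{-\varepsilon t/2}.$$
We may therefore take $\Psi_*(\tau)=C\lambda^{-\delta}\langle\tau\rangle^{-\delta}e^{-\varepsilon\tau/2}$.

The right side above has integral $O(\lambda^\delta)$, so $|\Psi(0)|\le C$. By (2), removing the factor $e^{-s(y+\varepsilon)}$ costs $C|y+\varepsilon|^\delta$. Finally, $\mu=O(\lambda)$ by the moment bound in Lemma 3, and $I$ is Hölder continuous in $\mu$. ∎

## 3. The dynamics on Wick polynomials

Write $b_{(k,+)}=b(k)$ and $b_{\bar\alpha}=\overline{b_\alpha}$. Write also
$$H=\tfrac12\langle\phi,Q\phi\rangle+\lambda U,\qquad U=\sum_xV(\phi_x),$$
where $Q\ge c>0$ and $V$ is convex. By the choice of $\omega_*$, the operator $Q_*=Q+\lambda\mathbb E\nabla^2V(\phi_0)$ satisfies $\frac12\langle\phi,Q_*\phi\rangle=\sum_k|b(k)|^2$. If $v_*$ is $v$ with $\omega_*$ in place of $\omega$, then
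$$U=\frac1{24|\Lambda|}\sum_{k_0+\dots+k_3=0}v_*\,b_{\alpha_0}b_{\alpha_1}b_{\alpha_2}b_{\alpha_3},\qquad\dot b_\alpha=-ie_\alpha\frac{\partial H}{\partial b_{\bar\alpha}}. \tag{5}$$

**Lemma 3.** *Odd cumulants of the field vanish. The even ones have the form*
$$\kappa(b_{\alpha_1},\dots,b_{\alpha_n})=|\Lambda|^{1-n/2}\,\mathbf 1\Big(\sum k_j=0\Big)\,c_n,$$
*where $c_2=\mathbf 1(\alpha_1=\bar\alpha_2)+O(\lambda^2)$ and $|c_n|\le\lambda(Cn)^{Cn}$ for all $n\ge4$.*

*Proof.* The measure is even and uniformly log-concave, so $\mathbb E|\phi_x|^n\le(Cn)^{n/2}$. The Helffer–Sjöstrand formula [HS] states
$$\operatorname{Cov}(F,F')=\mathbb E\langle\nabla F,(-\Delta+\nabla H\cdot\nabla+\nabla^2H)^{-1}\nabla F'\rangle .$$
Conjugate the operator by the site weight $e^{\theta\operatorname{dist}(x,\operatorname{supp}F')}$. This changes only $Q$, and by $O(\theta)$ in norm, because the kernel of $Q$ decays exponentially. For small fixed $\theta$ the real part stays above $c/2$. Hence
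$$|\operatorname{Cov}(F,F')|\le Ce^{-\theta\operatorname{dist}(\operatorname{supp}F,\operatorname{supp}F')}\|\nabla F\|_{L^2}\|\nabla F'\|_{L^2}.$$

Consider $n$ monomials of degree at most three, at sites $x_1,\dots,x_n$. Let $r$ be the largest distance between the two parts of a bipartition of these sites. Expand their joint cumulant into moments and factorize each moment across that bipartition. The factorized expression vanishes, so the cumulant is at most $(Cn)^{Cn}e^{-\theta r}$. All the sites lie within distance $nr$ of $x_1$. Thus the absolute sum over $x_2,\dots,x_n$ is at most $(Cn)^{Cn}$.

In the measure tilted by $e^{h\cdot\phi}$, integration by parts gives $Q\mathbb E_h\phi+\lambda\mathbb E_h\nabla U=h$. Differentiate $n-1\ge3$ times at $h=0$. Since $Q^{-1}$ has a summable kernel, the bound on the $n$th cumulant of $\phi$ gains a factor $\lambda$.

Differentiating once shows that $Q_*\operatorname{Cov}(\phi)$ equals the identity plus $\lambda$ times fourth cumulants, which are $O(\lambda)$ in $\ell^1$. Fourier transformation finishes the proof. ∎

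Let $\mathcal F_n$ be the homogeneous polynomials of degree $n$ in commuting variables $z_\alpha$. Use the Fock inner product, in which $\|1\|=1$ and $z_\alpha^*=\partial_\alpha$. Then $\mathcal F_n$ is isometric to the symmetric $\ell^2$ functions of $n$ particles. We call an operator *diagonal* if it multiplies by a symmetric function of the particles. Examples are
$$\Omega=\sum_\alpha e_\alpha z_\alpha\partial_\alpha,\qquad\Gamma=\sum_\alpha\Gamma_\alpha z_\alpha\partial_\alpha,\qquad\tilde\Gamma=\sum_\alpha\tilde\Gamma_\alpha z_\alpha\partial_\alpha .$$

The Wick map $J$ into $L^2(\text{Gibbs})$ is defined by the identity of formal power series
$$Je^{h\cdot z}=e^{h\cdot b}/\mathbb Ee^{h\cdot b}.$$
We use the standard diagram formula [GS, LM]. The expectation of a product of Wick monomials is the sum of products of cumulants over all partitions with no block inside a single monomial. Their joint cumulant is the sum over the connected such partitions.

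For two Wick polynomials, the leading parts of the pair blocks give the Fock inner product. Any other block is a matrix that conserves total momentum. Its Hilbert–Schmidt norm at fixed total momentum is at most $2^{n/2}\sup|c_n|$, where $n$ is the size of the block. There are at most $\mathfrak c$ partitions. So for homogeneous $u,u'$,
$$|\langle Ju,Ju'\rangle-\langle u,u'\rangle|\le\mathfrak c\lambda\|u\|\|u'\|,\qquad\|Ju\|\le2\|u\|. \tag{6}$$

A *vertex* with $r\ge1$ inputs and $s\in\{1,2,3\}$ outputs is an operator
$$\mathcal V=|\Lambda|^{1-(r+s)/2}\sum w(\beta;\alpha)\,z_{\beta_1}\cdots z_{\beta_s}\partial_{\alpha_1}\cdots\partial_{\alpha_r}.$$
Here, and in (7), the inputs and outputs have equal total momentum. The *size* of $\mathcal V$ is $\sup|w|$.

Let $\mathcal L=\{\cdot,H\}$ be the skew-adjoint generator of the flow on $L^2(\text{Gibbs})$. Its domain contains all polynomials.

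**Lemma 4.** *We have $\mathcal LJ=J(-i\Omega+\Theta)$, where $\Theta=\lambda(A_++A_0+A_-)+B$ and*
$$\begin{aligned}A_+&=-\frac i{6|\Lambda|}\sum e_\alpha\,v_*(\bar\alpha,\beta_1,\beta_2,\beta_3)\,z_{\beta_1}z_{\beta_2}z_{\beta_3}\partial_\alpha,\\ A_0&=-\frac i{4|\Lambda|}\sum(e_{\alpha_1}+e_{\alpha_2})\,v_*(\bar\alpha_1,\bar\alpha_2,\beta_1,\beta_2)\,z_{\beta_1}z_{\beta_2}\partial_{\alpha_1}\partial_{\alpha_2},\\ A_-&=-\frac i{6|\Lambda|}\sum(e_{\alpha_1}+e_{\alpha_2}+e_{\alpha_3})\,v_*(\bar\alpha_1,\bar\alpha_2,\bar\alpha_3,\beta)\,z_\beta\partial_{\alpha_1}\partial_{\alpha_2}\partial_{\alpha_3}.\end{aligned} \tag{7}$$
*The remainder $B$ is a sum of vertices. One has $r=s=2$ and size $O(\lambda^3)$. For each $r\ge3$ there is one with $s\le2$, $r+s$ even, and size at most $\lambda^2(Cr)^{Cr}$.*

*Proof.* Let $\mathbb E_h$ be the expectation tilted by $e^{h\cdot b}$. For a polynomial $F$,
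$$F(b)\,Je^{h\cdot z}=J\big(\mathbb E_h[F(b+z)]\,e^{h\cdot z}\big),$$
as one checks on exponentials $F$. Apply this to $F=h\cdot\dot b$ and expand in $z$. The term of degree zero vanishes by stationarity, since $\mathbb E\mathcal Le^{h\cdot b}=0$. With subscripts on $U$ denoting derivatives, the other terms are
$$-i\sum_\alpha e_\alpha h_\alpha\Big(z_\alpha+\lambda\sum(\mathbb E_h-\mathbb E)[U_{\bar\alpha\beta}]z_\beta+\frac\lambda2\sum\mathbb E_h[U_{\bar\alpha\beta_1\beta_2}]z_{\beta_1}z_{\beta_2}+\frac\lambda6\sum U_{\bar\alpha\beta_1\beta_2\beta_3}z_{\beta_1}z_{\beta_2}z_{\beta_3}\Big).$$
Expand $\mathbb E_hb_\nu$ and $\mathbb E_h[b_\nu b_{\nu'}]=\mathbb E_hb_\nu\,\mathbb E_hb_{\nu'}+\operatorname{Cov}_h(b_\nu,b_{\nu'})$ in cumulants, and replace $h$ by $\partial$.

The leading terms $\mathbb E_hb_\nu\approx h_{\bar\nu}$ and $(\mathbb E_h-\mathbb E)[b_\nu b_{\nu'}]\approx h_{\bar\nu}h_{\bar\nu'}$ give (7). Every other term contains the $O(\lambda^2)$ part of $c_2$, or some $c_n$ with $n\ge4$. Lemma 3 gives the stated sizes and powers of $|\Lambda|$; in the term with $\operatorname{Cov}_h$, the one free momentum sum contributes a factor $|\Lambda|$. ∎

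## 4. An a priori bound for the true resolvent

Fix $E\in\mathbb R$. For $\varepsilon\le\eta\le1$ define the diagonal operators
$$\rho_\eta=(\eta^2+(\Omega-E)^2)^{1/2},\qquad\rho=\rho_\varepsilon .$$
Call a configuration of particles *generic* if no nonempty proper subcollection has total momentum in $\mathcal E$. Let $P$ be the diagonal projection onto generic configurations.

**Lemma 5.** *Let $\mathcal V$ be a vertex of size at most one, acting on $\mathcal F_n$. Uniformly in $E$:*

*(i) $\|\mathcal V\|\le\ell^{Cr}$. The same bound holds for $\rho^{-1/2}\mathcal V$ if $s=3$, and for $\mathcal V\rho^{-1/2}$ if $r\ge3$.*

*(ii) If $r=s=2$ and $n\ge3$, then $\|\rho^{-1/2}\mathcal V\rho^{-1/2}P\|\le\ell^C\lambda^{-1+\gamma}$.*

*(iii) $\|(1-P)\mathcal VP\|\le\mathfrak c\lambda^{1+\gamma}$.*

*Proof.* Up to a factor at most $(n+s)^{(r+s)/2}$, $\mathcal V$ applies its kernel to the first $r$ arguments and then symmetrizes. Fix the other particles, the signs, and the total momentum of the inputs. The Hilbert–Schmidt bound for the resulting matrix gives, for diagonal $D_1,D_2$,
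$$\|D_1\mathcal VD_2\|\le(2n+2s)^{(r+s)/2}\sup\big(\operatorname{Av}_{\rm out}|D_1|^2\,\operatorname{Av}_{\rm in}|D_2|^2\big)^{1/2}. \tag{8}$$
The supremum is over the fixed data. Lemma 1 now gives (i); if $r>3$, first fix all but three inputs. It also gives (ii), because the two inputs form a proper subcollection.

For (iii), we may assume that some input compatible with the fixed data is generic. Consider a nonempty proper subcollection of the output configuration. If it contains all or none of the $s$ new particles, its momentum equals that of a nonempty proper subcollection of the input, so it is not in $\mathcal E$. Otherwise its momentum is uniformly distributed under $\operatorname{Av}_{\rm out}$. Hence $\operatorname{Av}_{\rm out}(1-P)\le2^{n+s}\lambda^{2+2\gamma}$. ∎

Since $\rho\ge\varepsilon$, Lemmas 4 and 5 give, on $\mathcal F_n$,
$$\|(1-P)\Theta P\|\le\mathfrak c\lambda^{2+\gamma},\qquad\|\rho^{-1/2}B\rho^{-1/2}\|\le\mathfrak c\lambda,\qquad\|\rho^{-1/2}\lambda A_0\rho^{-1/2}P\|\le\mathfrak c\lambda^\gamma\ \ (n\ne2). \tag{9}$$

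The operator $\Theta$ preserves the parity of the degree. From now on we work either in odd degrees with $|E|\le C$, or in positive even degrees with $E=0$. Put $R_\eta=(\eta-iE-\mathcal L)^{-1}$ and
$$\|u\|_-=\lambda\|\rho^{-1/2}u\|,\qquad\|u\|_+=\lambda^{-1}\|\rho^{1/2}u\|.$$
These norms are dual to each other, and $\|u\|_-\le\|u\|\le\|u\|_+$.

**Proposition 6.** *There is a constant $A$ such that, for every fixed $\zeta\ge1$ and all small $\lambda$,*
$$\|\varepsilon R_{\varepsilon\zeta}Ju\|\le7\ell^A\|u\|_-\qquad\text{for }u\in P\mathcal F_n,\ n\le2N .$$

*Proof.* Let $\eta=\varepsilon\ell^{2A}$ and
$$M_n=\max_{j\le n}\ \eta^{1/2}\big\|R_\eta J\rho_\eta^{1/2}P\big\|_{\mathcal F_j\to L^2}.$$
Since $\|R_\eta\|\le1/\eta$ and $\rho_\eta\le C\ell$, we have $M_n\le1/\lambda$ if $A\ge1$.

With $G_0=(\eta+i(\Omega-E))^{-1}$, Lemma 4 gives
$$R_\eta J=JG_0+R_\eta J(1-P)\Theta G_0+R_\eta JP\Theta G_0 .$$
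Multiply on the right by $\eta^{1/2}\rho_\eta^{1/2}P$, and note that $|G_0|=\rho_\eta^{-1}$. The first term has norm at most $2$. By (9), the second has norm at most $\mathfrak c\lambda^{2+\gamma}/\eta\le1$. The third is at most $M_{n+2}$ times the sum, over output degrees, of the norms of $\rho_\eta^{-1/2}\Theta\rho_\eta^{-1/2}P$.

By Lemma 5(i), $\lambda A_\pm$ contribute at most $\ell^C\lambda\eta^{-1/2}$ to that sum. So does $\lambda A_0$ on $\mathcal F_2$: there $A_0$ is a bounded operator times $\Omega$, and $|\Omega|\le\rho_\eta\le C$ because $E=0$. All other contributions are covered by (9). Therefore
$$M_n\le3+\ell^{C_1-A}M_{n+2},$$
with $C_1$ independent of $A$. Choose $A=C_1+2/a$, so that $\ell^{(C_1-A)N}\le\lambda$. Iterating $N$ times gives $M_{2N}\le7$.

Finally, $R_{\varepsilon\zeta}=(1+(\eta-\varepsilon\zeta)R_{\varepsilon\zeta})R_\eta$, and the first factor has norm at most $\ell^{2A}$. Thus
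$$\|\varepsilon R_{\varepsilon\zeta}Ju\|\le7\varepsilon\ell^{2A}\eta^{-1/2}\|\rho_\eta^{-1/2}u\|\le7\ell^A\|u\|_-.\qquad∎$$

## 5. An approximate solution of the resolvent equation

Fix $\zeta\ge3$, and define the diagonal operators
$$Y=\varepsilon(\zeta-1)+i(\Omega-E)+\varepsilon\tilde\Gamma,\qquad G=(Y+\varepsilon)^{-1}.$$
Since $\operatorname{Re}G^{-1}\ge\varepsilon$ and $|\tilde\Gamma|\le b_0\ell$, we have $|G|\le\ell^C\rho^{-1}$. Lemma 5(i) then gives
$$\|\lambda GPA_+u\|_+\le\ell^C\|u\|. \tag{10}$$

**Lemma 7.** *For $F:[0,\infty)\to\mathcal F_n$,*
$$\Big\|\int_0^\infty e^{-sY}A_+F(s)\,ds\Big\|^2\le\ell^C\int_0^\infty e^{-2\varepsilon s}\|F(s)\|^2ds .$$

*Proof.* By duality and Plancherel's theorem, it suffices to show
$$\int_{\mathbb R}\|A_+^*(Y^*-\varepsilon+iE')^{-1}u\|^2dE'\le\ell^C\|u\|^2 .$$
Let $\rho'$ be $\rho$ with $E+E'$ in place of $E$. The inverse is diagonal and bounded by $\ell^C/\rho'$. Lemma 5(i) gives $\|A_+^*\min(\rho',1)^{-1/2}\|\le\ell^C$. For each configuration, $\int\min(\rho',1)\rho'^{-2}dE'\le C\ell$. ∎

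### 5.1 One splitting step

Let $\mathcal W$ be either $-A_-$ or $A_+^*$. It is a vertex with three inputs and one output. Its kernel $w$ is $\frac i6(e_{\alpha_1}+e_{\alpha_2}+e_{\alpha_3})v_*$ or $\frac i6e_\beta v_*$, respectively. For $\tau\ge0$ define a vector of polynomials, indexed by $\beta$:
$$(a_\tau u)_\beta=\frac{e^{-\varepsilon\tau}}{|\Lambda|}\sum_{k_1+k_2+k_3=k_\beta}w(\beta;\alpha)\,e^{-\tau\sum_j(ie_{\alpha_j}+\varepsilon\tilde\Gamma_{\alpha_j})}\,\partial_{\alpha_1}\partial_{\alpha_2}\partial_{\alpha_3}u .$$
Then $\mathcal Wu=\sum_\beta z_\beta(a_0u)_\beta$, and the map $(F_\beta)\mapsto\sum z_\beta F_\beta$ has norm at most $\ell^{1/2}$. Set
$$\mathcal O(u)=\Big(\int_0^\infty\|a_\tau u\|^2d\tau\Big)^{1/2}.$$
This measures the amplitude for three particles of $u$ to merge at some future time. It vanishes in degrees below three.

The proof of (8) gives $\|a_\tau\rho^{-1/2}\|\le\ell^Ce^{-\varepsilon\tau}$. Together with Lemma 5, this implies
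$$\|a_\tau GA_+\|\le\ell^Ce^{-\varepsilon\tau},\qquad\|a_\tau G(1-P)A_+P\|\le\mathfrak c\lambda^\gamma e^{-\varepsilon\tau}. \tag{11}$$

Put $\Gamma^{\mathcal W}=\Gamma$ if $\mathcal W=-A_-$. If $\mathcal W=A_+^*$, define $\Gamma^{\mathcal W}$ in the same way, but with $\sigma_0\omega(k_0)$ in place of $\sigma_0\omega(k_0)-D$ in (1). By (4), $\operatorname{Re}\Gamma^{\mathcal W}=\operatorname{Re}\Gamma$ in both cases.

**Lemma 8.** *If $u\in P\mathcal F_n$ and $n\ne2$, then*
$$\mathcal O(\lambda GPA_+u)+\|\mathcal WGPA_+u-\Gamma^{\mathcal W}u\|_-\le\ell^C\mathcal O(u)+\mathfrak c\lambda^\gamma\|u\|_+ .$$

*Proof.* By (11), and since $\lambda\|e^{-\varepsilon\tau}\|_{L^2}\le1$, we may omit $P$. By the Leibniz rule,
$$a_\tau GA_+u=T_0(\tau)+T_1(\tau)+T_2(\tau)+T_3(\tau),$$
where in $T_j$ exactly $j$ of the three derivatives fall on variables just created by $A_+$. In particle terms, one input particle splits into three, the intermediate configuration is multiplied by $G$, and three particles are absorbed, $j$ of them new. We also use the identity
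$$a_\tau G=\int_0^\infty e^{-sY}a_{\tau+s}\,ds, \tag{12}$$
in which $Y$ acts on the particles that are not absorbed.

*No new particle is absorbed.* By (12), $T_0(\tau)=\int_0^\infty e^{-sY}A_+a_{\tau+s}u\,ds$. Lemma 7 gives
$$\|T_0(\tau)\|^2\le\ell^C\int_0^\infty e^{-2\varepsilon s}\|a_{\tau+s}u\|^2ds .$$
So both $\|T_0(0)\|$ and $\lambda\|T_0\|_{L^2(d\tau)}$ are at most $\ell^C\mathcal O(u)$.

For the next two cases write $|u|=\lambda\rho^{-1/2}g$, so that $\|g\|=\|u\|_+$. Fix the signs, the uninvolved particles, and the total momentum of the involved ones. Let $\rho_{\rm in}$ and $\rho_{\rm mid}$ be the values of $\rho$ on the input and intermediate configurations. We take absolute values and suppress a common factor $\ell^Ce^{-\varepsilon\tau}$. Both cases are absent for $n=1$, so $n\ge3$.

*One new particle is absorbed.* Let $K$ be the total momentum of the two absorbed old particles. We may restrict to $K\notin\mathcal E$, since $u$ is generic. Let $K'$ be the total momentum of the two surviving new particles. Input and output each have two free momenta. By Cauchy–Schwarz,
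$$\big(\lambda\operatorname{Av}_{\rm in}\rho_{\rm mid}^{-1}\rho_{\rm in}^{-1/2}g\big)^2\le\varepsilon\operatorname{Av}_{\rm in}\frac{\mathbf 1(K\notin\mathcal E)}{\rho_{\rm mid}\rho_{\rm in}}\cdot\operatorname{Av}_{\rm in}\frac{g^2}{\rho_{\rm mid}}.$$
If $\Delta$ is the change of energy in the splitting, then
$$\frac1{\rho_{\rm mid}\rho_{\rm in}}\le\frac{\rho_{\rm mid}^{-1}+\rho_{\rm in}^{-1}}{|\Delta|_\varepsilon}.$$
At fixed output, $\Delta$ depends only on $K$. Averaging the numerator over the old pair at fixed $K$ gives at most $2m(K)\le2/\lambda$. The momenta of the parent and the absorbed new particle differ by $K'$, so $\operatorname{Av}_K|\Delta|_\varepsilon^{-1}\le m(K')$. The first factor is thus at most $2\lambda m(K')$.

At fixed input, averaging first over the surviving pair at fixed $K'$ gives
$$\operatorname{Av}_{\rm out}\,m(K')\rho_{\rm mid}^{-1}\le\operatorname{Av}m^2\le\ell^C .$$
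Hence $\|T_1(\tau)\|\le\ell^C\lambda^{1/2}e^{-\varepsilon\tau}\|u\|_+$.

*Two new particles are absorbed.* Let $k$ be the momentum of the parent and $k'$ that of the surviving new particle. The parent and the absorbed old particle have a fixed total momentum $K\notin\mathcal E$. Averaging $\rho_{\rm mid}^{-1}$ over the absorbed new pair gives at most $m(k-k')$. The $L^2$ norm in $k'$ of $\lambda\operatorname{Av}_km(k-k')\rho_{\rm in}^{-1/2}g$ is at most
$$\lambda(\operatorname{Av}m^2)^{1/2}\,m(K)^{1/2}\,(\operatorname{Av}g^2)^{1/2}.$$
Hence $\|T_2(\tau)\|\le\ell^C\lambda^{1/2}e^{-\varepsilon\tau}\|u\|_+$.

*All three new particles are absorbed.* By (12),
$$T_3(\tau)_\beta=\sum_{\alpha:\,k_\alpha=k_\beta}\int_0^\infty e^{-sY}\Phi_{\beta\alpha}(\tau+s)\,ds\ \partial_\alpha u .$$
Each $\Phi_{\beta\alpha}$ is a finite sum of functions as in Lemma 2. Its weight is six times the product of the kernels of $\mathcal W$ and $A_+$. Thus $\lambda\|T_3\|_{L^2(d\tau)}\le\ell^C\lambda^\delta\|u\|$.

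It remains to evaluate $\sum_\beta z_\beta T_3(0)_\beta$. The terms with $\sigma_\beta=-\sigma_\alpha$ have bounded coefficients and change $\Omega$ by at least $2\min\omega$. The product of the values of $\rho$ before and after is then at least $c\varepsilon$. These terms contribute at most $\ell^C\lambda\|u\|_+$ in the norm $\|\cdot\|_-$.

For $\beta=\alpha$, we have $Y=y-ie_\alpha$ with $\operatorname{Re}y\ge0$ and $|y|\le\ell^C\rho_{\rm in}$. The weight is $\frac16e_\alpha(e_{\alpha_1}+e_{\alpha_2}+e_{\alpha_3})v_*^2$ or $\frac16e_\alpha^2v_*^2$. By Lemma 2 and the substitution $\alpha_j\to\bar\alpha_j$, the coefficient is
$$\Gamma^{\mathcal W}_\alpha+O(\lambda^\gamma+\ell^C\rho_{\rm in}^\delta).$$
Since $\|\rho^\delta u\|\le\lambda^{2\delta}\|u\|_+$, the lemma follows. ∎

### 5.2 Degree two

Degree two is different because the total momentum may be exceptional. This is where the gain terms of $\mathcal C$ arise. For $|K|\le C\varepsilon$ put
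$$u^f=|\Lambda|^{-1/2}\sum_kf(k)\,z_{(k+K,+)}z_{(-k,-)} .$$
Then $Ju^f=X_K(f,0)$ and $\|u^f\|^2=\operatorname{Av}|f|^2$.

**Lemma 9.** *For smooth $f$ and $E=0$,*
$$\mathcal O(\lambda GPA_+Pu^f)+\|A_-GPA_+Pu^f+u^{\mathcal Cf}\|_-\le\mathfrak c\lambda^\gamma .$$

*Proof.* Lemma 1 gives $\|(1-P)u^f\|\le C\lambda^{1+\gamma}$. By (11), we may therefore omit both projections. From (7),
$$A_+u^f=|\Lambda|^{-3/2}\sum_{k_0+\dots+k_3=K}c(\alpha_0,\dots,\alpha_3)\,z_{\alpha_0}z_{\alpha_1}z_{\alpha_2}z_{\alpha_3}.$$
The symmetrized coefficient $c$ is a finite sum of products of smooth functions of the individual momenta, depending smoothly on $K$ and $\mu$. At $K=0$, the particle that splits is the conjugate of the one that does not. Hence $c=\frac i{24}v\chi_f$ at $K=0$, $\mu=0$.

By (12), $(a_\tau GA_+u^f)_\beta$ is a combination of the two variables $z_{\alpha_0}$ with $k_0+k_\beta=K$. Each coefficient is $|\Lambda|^{-1/2}$ times a finite sum of functions $\Psi(\tau)$ from Lemma 2, with energy parameter $-e_{\alpha_0}$ and $|y|\le\ell\varepsilon$. This proves the bound on $\mathcal O$.

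Now take $\tau=0$. The terms $z_\beta z_{\alpha_0}$ with equal signs have $\rho\ge c>0$, so they contribute $O(\lambda)$ in the norm $\|\cdot\|_-$. For opposite signs, Lemma 2 and Hölder continuity show that the coefficient in $A_-GA_+u^f$ is $|\Lambda|^{-1/2}(I_{\alpha_0}+O(\lambda^\gamma))$, where
$$I_{\alpha_0}=\frac16\int_0^\infty dt\int_{\alpha_0}(D-\sigma_0\omega(k_0))\,v^2\chi_f\,e^{-itD}.$$
Either factor of $z_{(k+K,+)}z_{(-k,-)}$ can be $z_{\alpha_0}$. Conjugating all four particles changes the signs of $D$, $\sigma_0$ and $\chi_f$. So, up to $O(\lambda^\gamma)$, the total coefficient is $|\Lambda|^{-1/2}$ times
$$I_{(k,+)}+I_{(-k,-)}=\frac\pi3\int_{(k,+)}(D-\omega(k))\,v^2\chi_f\,\delta(D)=-\mathcal Cf(k).\qquad∎$$

### 5.3 The construction

Let $\mathcal G=i\xi\cdot\nabla\omega+\mathcal C$. We treat two cases, each with an initial vector $u_{n_0}$ and a source $u^\sharp$.

* For Theorem 1(a): $n_0=1$, $E=\omega_*(k_\lambda)$, $u_1=z_{(k_\lambda,+)}$ and $u^\sharp=(\zeta+\Gamma_{(k,+)})u_1$.
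* For Theorem 1(b): $n_0=2$, $E=0$, $u_2=Pu^f$ with $f$ smooth, and $u^\sharp=u^{(\zeta+\mathcal G)f}$.

Let $n_1\in\{2N-3,2N-2\}$ have the parity of $n_0$. Define
$$u_{n+2}=\lambda GPA_+u_n,\qquad u=u_{n_0}+u_{n_0+2}+\dots+u_{n_1}.$$

**Proposition 10.** *There is $\zeta_0$, depending only on the model, such that for each fixed $\zeta\ge\zeta_0$,*
$$\|\varepsilon R_{\varepsilon\zeta}Ju^\sharp-Ju\|\to0 .$$

*Proof.* Iterating (10) gives $\|u_n\|_+\le\mathfrak c$. Lemmas 8 and 9 then give, by induction, $\mathcal O(u_n)\le\mathfrak c\lambda^\gamma$ for both choices of $\mathcal W$. Indeed, there are at most $N$ steps, and each multiplies the previous error by $\ell^C$. Consequently
$$\|\mathcal WGPA_+u_n-\Gamma^{\mathcal W}u_n\|_-\le\mathfrak c\lambda^\gamma\qquad(n\ne2). \tag{13}$$

*The flux identity.* Let $F_n=\langle u_n,(\zeta+\operatorname{Re}\tilde\Gamma)u_n\rangle$. For $n>n_0$, (13) with $\mathcal W=A_+^*$ gives
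$$F_{n+2}=\varepsilon^{-1}\operatorname{Re}\langle u_{n+2},G^{-1}u_{n+2}\rangle=\operatorname{Re}\langle A_+^*GPA_+u_n,u_n\rangle=\langle u_n,\operatorname{Re}\tilde\Gamma\,u_n\rangle+O(\mathfrak c\lambda^\gamma).$$
On $\mathcal F_n$ we have $0\le\operatorname{Re}\tilde\Gamma\le b_0n$. Hence
$$F_{n+2}\le\frac{b_0n}{\zeta+b_0n}F_n+\mathfrak c\lambda^\gamma .$$
Also $F_{n_0+2}\le\ell^C$ by (10). Multiplying these factors gives
$$\|u_{n_1}\|^2\le C_\zeta\,\ell^CN^{-\zeta/(2b_0)}+\mathfrak c\lambda^\gamma. \tag{14}$$

*The residual.* By Lemma 4, $Ju=\varepsilon R_{\varepsilon\zeta}J\mathcal R$ with $\mathcal R=\varepsilon^{-1}(\varepsilon\zeta+i(\Omega-E)-\Theta)u$. The recursion for $u_n$ gives the exact identity
$$\begin{aligned}\mathcal R={}&\big(\zeta+i\varepsilon^{-1}(\Omega-E)-PA_-GPA_+\big)u_{n_0}\\&-\sum_{n_0<n<n_1}P(\tilde\Gamma+A_-GPA_+)u_n-\varepsilon^{-1}P(\lambda A_0+B)u\\&-\varepsilon^{-1}(1-P)\Theta u\\&-(\tilde\Gamma+\lambda^{-1}PA_+)u_{n_1}.\end{aligned}$$
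We apply $\varepsilon R_{\varepsilon\zeta}J$ degree by degree. We use either Proposition 6 or the trivial bound $\|\varepsilon R_{\varepsilon\zeta}J\|\le2$.

The first line equals $u^\sharp$, plus a vector of norm $o(1)$, plus a generic vector with $\|\cdot\|_-\le\mathfrak c\lambda^\gamma$. For $n_0=1$ this follows from (13). For $n_0=2$ it follows from Lemma 9 and the uniform convergence $\varepsilon^{-1}(\omega_*(k+K)-\omega_*(k))\to\xi\cdot\nabla\omega(k)$.

The second line is generic and has $\|\cdot\|_-\le\mathfrak c\lambda^\gamma$, by (13) and (9). The only term these do not cover is $\lambda^{-1}PA_0u_2$. It has norm $O(\lambda)$, because $\|A_0u_2\|\le C\|\Omega u_2\|\le C\varepsilon$.

The third line has norm at most $\mathfrak c\lambda^\gamma$, by (9).

The fourth line is generic and has $\|\cdot\|_-\le\ell^C\|u_{n_1}\|$, by Lemma 5(i).

Together with (14), these bounds give
$$\|\varepsilon R_{\varepsilon\zeta}Ju^\sharp-Ju\|\le o(1)+C_\zeta\,\ell^{A+C}N^{-\zeta/(4b_0)}.$$
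The exponent $A+C$ is independent of $\zeta$, and $N\ge\ell^{1/2}$. So the right side tends to zero when $\zeta>8b_0(A+C)$. ∎

## 6. Proof of Theorem 1

**Parts (a) and (b).** Fix $\zeta\ge\zeta_0$. Pair Proposition 10 with $Ju_1$ or $Ju^g$, and use (6) and $\|u_n\|\le\mathfrak c$. This gives
$$\langle Ju_1,\varepsilon R_{\varepsilon\zeta}Ju_1\rangle\to\frac1{\zeta+\Gamma_{(k,+)}},\qquad\langle Ju^g,\varepsilon R_{\varepsilon\zeta}Ju^{(\zeta+\mathcal G)f}\rangle\to\langle g,f\rangle .$$
The operator $\mathcal G$ is bounded and has nonnegative real part. So the continuous functions $(\zeta+\mathcal G)f$, with $f$ smooth, are dense in $L^2$. By (6) and $\|\varepsilon R_{\varepsilon\zeta}\|\le1$, it follows that for all continuous $f,g$,
$$\langle Ju^g,\varepsilon R_{\varepsilon\zeta}Ju^f\rangle\to\langle g,(\zeta+\mathcal G)^{-1}f\rangle .$$

Let $X$ be $Ju_1$ or $Ju^f$, and let $c(t)$ be $e^{-t\Gamma_{(k,+)}}$ or $\langle f,e^{-t\mathcal G}f\rangle$, respectively. By the spectral theorem,
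$$\langle X,e^{t(\mathcal L+iE)/\varepsilon}X\rangle=\int e^{itx}\,d\nu_\lambda(x)$$
for positive measures $\nu_\lambda$, whose masses tend to $c(0)$. We have proved
$$\int\frac{d\nu_\lambda(x)}{\zeta-ix}\to\int_0^\infty e^{-\zeta t}c(t)\,dt\qquad\text{for every }\zeta\ge\zeta_0 .$$

Let $\nu$ be a vague limit point of $\nu_\lambda$. The integrand on the left vanishes at infinity, so uniqueness of Laplace transforms gives $\int e^{itx}d\nu=c(t)$ for all $t\ge0$. This determines $\nu$ and shows that no mass is lost. Hence $\nu_\lambda\to\nu$ weakly, and the Fourier transforms converge locally uniformly. This proves (a), and (b) for $g=f$. Polarization gives (b) in general.

**Part (c).** By stationarity we may take all times positive. Fix $t>0$. The closed span in $L^2(\nu)$ of the functions $(\zeta-ix)^{-1}$, $\zeta\ge\zeta_0$, contains their $\zeta$-derivatives. It therefore contains $(1-itx/n)^{-n}$ for large $n$, and hence $e^{itx}$.

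Since $\nu_\lambda\to\nu$ weakly, $X_0(f,t)$ can be approximated by a fixed finite combination of the vectors $\varepsilon R_{\varepsilon\zeta}Ju^f$, with arbitrarily small limiting $L^2$ error. By density and Proposition 10, each of these vectors can be approximated in the same sense by a polynomial $Ju$ from Section 5.3. It suffices to show that joint cumulants of order $p\ge3$ of such polynomials tend to zero.

By its recursion, $u_n$ has coefficients supported on total momentum zero and bounded by $\lambda^{-Cn}|\Lambda|^{-(n-1)/2}$. Apply the diagram formula to $p$ such terms, and consider a connected partition with $M$ legs and $r$ blocks. The powers of $|\Lambda|$ are as follows:

* the coefficients give $|\Lambda|^{(p-M)/2}$;
* the cumulants give $|\Lambda|^{r-M/2}$, by Lemma 3;
* the momentum sums give $|\Lambda|^{M-p-r+1}$, since momentum is conserved at every vertex of a connected graph with $M$ edges and $p+r$ vertices.

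The joint cumulant is therefore at most $\exp(C_p\ell^2)|\Lambda|^{1-p/2}$. The same holds with complex conjugates. This tends to zero when $L\ge e^{\ell^3}$. So all limit points are Gaussian, and (b) identifies the covariance. ∎

## 7. Proof of Theorem 2

### 7.1 Dispersion

It suffices to prove, for some $\delta>0$,
$$\|S_t\|_{\ell^4}^2\le C\langle t\rangle^{-1-\delta}. \tag{15}$$
Indeed, $\|S_t\|_3^3\le\|S_t\|_2\|S_t\|_4^2$ gives (D1). Also $|S_t^\pm|\le1$ and $\|S_t^\pm\|_{L^2}=\|S_t\|_4^2$, which gives (D2).

For NLS, $S_t^-(K)=\prod_jJ_0(4t\sin(K_j/2))$, where the Bessel function satisfies $|J_0(s)|\le C\langle s\rangle^{-1/2}$. So $\|S_t\|_4^4\le C(t^{-1}\log t)^d$ for $t\ge2$. This proves (15) when $d\ge3$.

For the crystal, write $\omega$ for $\omega_\mu$; all bounds below are uniform in small $\mu$. We first claim that
$$\big|\{k:|\nabla\omega(k)-y|\le h\}\big|\le Ch^2\log(1/h)\qquad(y\in\mathbb R^d,\ 0<h\le\tfrac12). \tag{16}$$
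We may assume $|y|\le C$. Restrict to a slice $|\omega(k)-w|\le h$. Since $\partial_j\omega=\sin k_j/\omega$, on this slice $|\sin k_j-wy_j|\le Ch$ for every $j$.

For $j=1,2$, this confines $k_j$ to a set of measure at most $Ch(|1-|wy_j||+h)^{-1/2}$. Given $k_1,\dots,k_{d-1}$, both $\sin k_d$ and $\cos k_d$ are determined to within $Ch$, so $k_d$ lies in a set of measure $Ch$. Integrating the product against $dw/h$ over a bounded interval, and applying Cauchy–Schwarz, gives (16).

Next, let $t\ge2$, and let $\theta$ be a cutoff whose $j$th derivatives are $O(t^{j/2})$. Put $\varphi(k)=k\cdot x/t-\omega(k)$. Repeated integration by parts with the operator $(1+t|\nabla\varphi|^2)^{-1}(1-i\nabla\varphi\cdot\nabla)$ gives, for every $M$,
$$\Big|\int\theta e^{it\varphi}dk\Big|\le C_M\int_{\operatorname{supp}\theta}\big\langle t^{1/2}(\nabla\omega-x/t)\big\rangle^{-M}dk. \tag{17}$$

The function $Z=\omega^{d+2}\det\nabla^2\omega$ is a trigonometric polynomial of bounded degree, and $Z(0)\ge m_0^2$. The Remez inequality gives $|\{|Z|\le2\tau\}|\le C\tau^c$ for some $c>0$. Take $\tau=t^{-1/(8d)}$. Use a smooth function of $Z/\tau$ to split $S_t=S'+S''$, with Fourier supports in $\{|Z|\le2\tau\}$ and $\{|Z|\ge\tau\}$.

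By (16), (17) and a dyadic decomposition, $\|S'\|_\infty\le Ct^{-1}\log t$. Also $\|S'\|_2^2\le C\tau^c$.

The set $\{|Z|\ge\tau\}$ is covered by $C\tau^{-d}$ balls on each of which $|\nabla\omega(k)-\nabla\omega(k')|\ge c\tau|k-k'|$. Within this set, the measure in (16) is thus at most $C\tau^{-2d}h^d$. By (17), $\|S''\|_\infty\le Ct^{-5/4}$. Also $\|S''\|_2\le1$.

Applying $\|\cdot\|_4^2\le\|\cdot\|_\infty\|\cdot\|_2$ to each piece proves (15).

### 7.2 Spectral gap and kernel

Write $\mathcal C=2\operatorname{Re}\Gamma_{(k,+)}+\mathcal K$, where $\mathcal K$ collects the terms $j=1,2,3$ of $\chi_f$. Represent $\delta(D)$ by a time integral. At time $t$, the kernel of each term of $\mathcal K$ is a bounded factor times a pair integral like $S^\pm_t$, with smooth weights. Its $L^2$ norm is at most $C\|S_t\|_4^2$. By (15), $\mathcal K$ is Hilbert–Schmidt.

For each $k$, choose $k_2$ with $\nabla\omega(k_2)\ne\nabla\omega(k)$. The function $\omega(k)+\omega(k_2)-\omega(k_3)-\omega(k+k_2-k_3)$ vanishes at $k_3=k$, with nonzero gradient. By (4), $\operatorname{Re}\Gamma_{(k,+)}>0$, and by continuity it is bounded below. Weyl's theorem gives the spectral gap.

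Only terms with $\sum\sigma_j=0$ contribute to $\mathcal C$. For NLS this follows from the form of $v$. For the crystal, $\omega(k)$ is the Euclidean length of $(m_0,2\sin(k_1/2),\dots,2\sin(k_d/2))$. Hence $\omega(k+k')<\omega(k)+\omega(k')$, which excludes the other resonances. Thus $1$ and $1/\omega$ lie in $\ker\mathcal C$, by (3).

The converse is Spohn's classification of collisional invariants [Sp2]; we include a proof. Let $f\in\ker\mathcal C$ and $\chi=\omega f$. The map
$$\varpi(k_1,k_2)=(k_1+k_2,\ \omega(k_1)+\omega(k_2))$$
is a submersion on an open set of full measure. By (3) and the coarea formula, $\chi(k_1)+\chi(k_2)$ is almost everywhere a function of $\varpi$.

Put $y=\nabla\omega(k_1)-\nabla\omega(k_2)$. The smooth vector fields
$$y_i(\partial_{1,j}-\partial_{2,j})-y_j(\partial_{1,i}-\partial_{2,i})$$
are divergence free and preserve $\varpi$. So $y\wedge(\nabla\chi(k_1)-\nabla\chi(k_2))=0$ in the sense of distributions. Its Fourier coefficient at $(x,x')$, with $x,x'\ne0$, gives
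$$(x\wedge x')\big(\hat\omega(x)\hat\chi(x')-\hat\omega(x')\hat\chi(x)\big)=0 .$$
By cubic symmetry, the support of $\hat\omega$ contains two nonparallel vectors. Every nonzero vector is nonparallel to one of them. Hence $\hat\chi$ is a multiple of $\hat\omega$ away from $0$, that is, $\chi\in\operatorname{span}\{1,\omega\}$. This proves (a).

### 7.3 Transport

Fourier transformation gives $j=\sum_k\partial_1\omega_*(k)|b(k)|^2$, which has mean zero. Since $\partial_1\omega_*=\partial_1\omega+O(\lambda)$, Theorem 1(b) gives the limit in Theorem 2(b). The function $\partial_1\omega$ is nonzero and odd, hence orthogonal to $\ker\mathcal C$. The spectral gap gives the remaining assertions of (b).

For (c), let $a_\xi=\xi\cdot\nabla\omega$. By parity $\Pi a_\xi\Pi=0$, so $\mathcal D(\xi)$ is well defined. For $\xi\ne0$ it is positive definite on $\ker\mathcal C$, because $a_\xi\ne0$ almost everywhere. Use the Hilbert expansion
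$$f_0=e^{-t\mathcal D(\xi)}f,\qquad f_1=-i\mathcal C^{-1}a_\xi f_0,\qquad f_2=-\mathcal C^{-1}(\partial_tf_0+ia_\xi f_1).$$
The last bracket is orthogonal to $\ker\mathcal C$, by the definition of $\mathcal D(\xi)$. Then
$$(\partial_t+i\kappa^{-1}a_\xi+\kappa^{-2}\mathcal C)(f_0+\kappa f_1+\kappa^2f_2)=O(\kappa)\quad\text{in }L^2 .$$
The associated semigroup is a contraction, so $e^{-t\kappa^{-2}(i\kappa a_\xi+\mathcal C)}f\to f_0(t)$. Together with Theorem 1(b), this proves (c). ∎
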